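\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fN}{\mathfrak{N}}

\begin{document}
\title[Landau damping in bounded domains]{Landau damping for the Vlasov-Poisson system in generic bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove nonlinear Landau damping, along a set of times of density one, for bounded weak solutions of finite energy of the Vlasov-Poisson system with specular reflection in a generic $C^{1}$ domain of $\R^{3}$. The electric field becomes stationary for data of any size having a suitable power tail in velocity, and it tends to zero for a neutral plasma of small free energy. No regularity of the data is required.
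\end{abstract}
\maketitle

\section{Introduction}

We consider a collisionless electron plasma enclosed in a bounded domain $\Omega\subset\R^{3}$ with a reflecting wall, and we ask what becomes of it for large times. The model is:
\begin{align}
f_{t}+v\cdot\nabla_{x}f+\nabla_{x}\phi\cdot\nabla_{v}f&=0, && x\in\Omega,\ v\in\R^{3},\label{V1}\\
\Delta\phi&=\rho-n_{0}, && x\in\Omega,\\
\partial\phi/\partial n&=A\cdot n, && x\in\partial\Omega,\\
f(0,x,v)&=f_{0}(x,v)\geq0, && x\in\Omega,\ v\in\R^{3},\\
f(t,x,v)&=f(t,x,v^{\ast}), && x\in\partial\Omega,\ v\in\R^{3}.\label{V5}
\end{align}
Here $\rho=\int f\,dv$, $n$ is the outer unit normal, $v^{\ast}=v-2(v\cdot n)n$, and $E=\nabla\phi$ is the electric field. The normal field at the wall is prescribed through a fixed smooth vector field $A$ on $\R^{3}$. The constant background $n_{0}$ is determined by
\[
n_{0}|\Omega|=\int_{\Omega}\rho\,dx-\int_{\partial\Omega}A\cdot n\,dS .
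\]
The case $A=0$ is the neutral plasma. The case $n_{0}=0$, $A\cdot n>0$ is the problem of Hwang and Vel\'{a}zquez \cite{HV}.

Global classical solutions were obtained in the whole space in \cite{Pf,LP}, in a half space in \cite{Guo}, and in bounded convex domains in \cite{HV}; see also \cite{CI,Wu}. Weak solutions exist without convexity \cite{We,Mi1,Mi2}, and their Lagrangian structure is described in \cite{FR}. These results do not describe the behaviour as $t\rightarrow\infty$. The system is reversible, the wall absorbs nothing, and the particles cannot disperse. The field can therefore settle down only through phase mixing, that is, through Landau damping.

On the torus, nonlinear Landau damping holds for small analytic or Gevrey perturbations of stable equilibria \cite{MV,BMM}. It fails in the energy space, since undamped BGK waves accumulate at the equilibria \cite{LZ}. There are small data results in unbounded domains, among them \cite{IN} in the plane and \cite{HPS} in convex domains with a conducting wall. The result closest in spirit to ours is that of Chaubet, Han-Kwan and Rivi\`{e}re \cite{CHR}. They derive relaxation from the chaotic free motion on an Anosov manifold, for small regular data and a smooth interaction kernel. We know of no nonlinear damping theorem for (\ref{V1})-(\ref{V5}) in a bounded domain with a curved wall, and of none for general large data in such a domain or on the torus.

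We show here that damping occurs in a dense $G_{\delta}$ set of $C^{1}$ domains, for weak solutions that are merely bounded and of finite energy. The set of domains does not depend on the solution. Every solution becomes isotropic at the wall. If $f_{0}\geq c(1+|v|)^{-6}$ for some $c>0$, the field becomes stationary, however large $f_{0}$ is. In the neutral case the field tends to zero as soon as the free energy is small, for instance near a Maxwellian. All these limits are taken along a set of times of density one.

The proof has two parts. The first is a category argument of the kind used for ergodicity in \cite{OU,KMS}; see \cite{Tr} for planar $C^{1}$ billiards. It uses the known fact that one reflection at a finely corrugated mirror resembles a random reflection \cite{Ba,Fe}. We need this for many reflections, uniformly over all the fields that the plasma may create. Such a field might focus particles back onto a point that they have already visited, and so undo the scattering. We exclude this by a symplectic argument. The second part consists of two rigidity theorems for solutions that are defined for all times and isotropic at the wall.

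The paper is organized as follows. Section 2 contains the definitions and the statements. Section 3 describes the characteristics of a rough field. In Section 4 we construct walls on which no field can focus, and in Section 5 walls that make every solution almost isotropic. Section 6 provides test functions for isotropic solutions. In Section 7 we prove the rigidity theorems and deduce the main results.

\section{Preliminary notation and statement of the main results.}

\subsection{The space of vessels.}

A \emph{vessel} is a bounded domain of $\R^{3}$ whose boundary, the \emph{wall}, is a connected $C^{1}$ surface. In the set $\fD$ of vessels, $\Omega_{k}\rightarrow\Omega$ means that $\Omega_{k}=\Xi_{k}(\Omega)$ for diffeomorphisms $\Xi_{k}$ tending to the identity in $C^{1}(\R^{3})$. Writing walls as graphs over a smooth surface $\Gamma$ identifies $\fD$ locally with an open subset of $C^{1}(\Gamma)$. Thus $\fD$ is a Baire space in which smooth vessels are dense. We write $\Omega_{k}\rightharpoonup\Omega$ if the $\Xi_{k}$ are only uniformly bi-Lipschitz and tend to the identity uniformly.

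Densities and fields are extended by zero outside $\Omega$ unless otherwise stated. We put $r=|v|$, $\theta=v/|v|$ and
\[
L_{E}=\partial_{t}+v\cdot\nabla_{x}+E\cdot\nabla_{v},\qquad
Mu=\int_{S^{2}}u\,\theta\,d\theta,\qquad
\bar{u}=\frac{1}{4\pi|\Omega|}\int_{\Omega\times S^{2}}u\,dx\,d\theta .
\]

\subsection{Weak solutions.}

A \emph{$K$-bounded solution} on a time interval is a function $f$, weakly-$\ast$ continuous in $t$, that solves (\ref{V1}) in distributions inside $\Omega\times\R^{3}$ and satisfies
\[
0\leq f\leq K,\qquad\int(1+|v|^{2})f(t)\,dx\,dv\leq K .
\]
The potential has mean zero and is defined by
\begin{equation}
\int_{\Omega}(\nabla\phi-A)\cdot\nabla\psi=-\int_{\Omega}(\rho-\operatorname{div}A)(\psi-\bar{\psi}),\qquad\psi\in H^{1}(\Omega).\label{Poi}
\end{equation}
The norms $\|\rho\|_{5/3}$, $\|\int vf\,dv\|_{5/4}$ and $\|E\|_{2}$ are then bounded in time. No reflection law is included in this definition. We say that $f$ has the trace $f_{\partial}$, with $0\leq f_{\partial}\leq K$, if
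\begin{equation}
\int f\,L_{E}u\,dx\,dv\,dt=\int f_{\partial}\,u\,(v\cdot n)\,dS\,dv\,dt\label{Green}
\end{equation}
for all $C^{1}$ functions $u$ of $(t,x,v)$ with compact support in $v$ and in the interior of the time interval. The solution is \emph{specular} if $f_{\partial}$ satisfies (\ref{V5}). It is \emph{isotropic} if $f_{\partial}$ depends only on $(t,x,|v|)$. In both cases mass is conserved and the continuity equation holds with no flux through the wall. For an isotropic solution the right-hand side of (\ref{Green}) vanishes whenever $Mu=0$ on the wall. A solution defined for all $t\in\R$ is called \emph{entire}.

The energy is $\mathcal{E}(f)=\int|v|^{2}f+\int|E|^{2}$. Let $f_{0}\geq0$ be bounded, with finite mass and energy. A specular solution on $[0,\infty)$ with $f(0)=f_{0}$ is \emph{admissible} if
\begin{equation}
\mathcal{E}(f(t))\leq\mathcal{E}(f_{0}),\qquad\int(f(t)-\lambda)_{+}\leq\int(f_{0}-\lambda)_{+}\qquad\text{for all }t,\lambda>0.\label{adm}
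\end{equation}
These are the solutions given in smooth vessels by the usual regularization (cf. \cite{We,Mi1,Mi2}), and Lemma \ref{comp} below then gives them in every vessel. We do not claim that they are unique. Our results apply to all of them.

Let $f_{0}^{\sharp}$ be the nonincreasing function of $|v|$ that is equimeasurable with $f_{0}$ on $\Omega\times\R^{3}$. The \emph{free energy} of Gardner \cite{Ga} is
\[
\mathcal{G}(f_{0})=\mathcal{E}(f_{0})-\int|v|^{2}f_{0}^{\sharp}.
\]

\subsection{The main results.}

A set $\mathcal{T}\subset(0,\infty)$ has density one if $|\mathcal{T}\cap(0,T)|/T\rightarrow1$ as $T\rightarrow\infty$. There is a dense $G_{\delta}$ set $\mathfrak{G}\subset\fD$, depending only on $A$, for which the three following theorems hold.

\begin{theorem}\label{T1}
Let $\Omega\in\mathfrak{G}$ and let $f$ be an admissible solution. There is a set $\mathcal{T}$ of density one such that every sequence $t_{k}\rightarrow\infty$ in $\mathcal{T}$ has a subsequence along which $f(t_{k}+\cdot)$ converges to an entire isotropic solution. The convergence is weak-$\ast$ for $f$ and strong in $L^{2}(\Omega)$ for $E$, locally uniformly in time.
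\end{theorem}

\begin{theorem}[Large data]\label{T2}
In the situation of Theorem \ref{T1}, assume that $f_{0}\geq c(1+|v|)^{-6}$ for some $c>0$. Then for every $\tau>0$
\[
\sup_{|s|\leq\tau}\|E(t+s)-E(t)\|_{L^{2}(\Omega)}\rightarrow0\qquad\text{as }t\rightarrow\infty,\ t\in\mathcal{T}.
\]
\end{theorem}

\begin{theorem}[Small free energy]\label{T3}
Let $A=0$, $\Omega\in\mathfrak{G}$ and $K>0$. There is $\delta>0$ with the following property. If $f_{0}\leq K$, $\int f_{0}+\mathcal{E}(f_{0})\leq K$ and $\mathcal{G}(f_{0})\leq\delta$, then every admissible solution satisfies
\[
\lim_{T\rightarrow\infty}\frac{1}{T}\int_{0}^{T}\|E(t)\|_{L^{2}(\Omega)}^{2}\,dt=0 .
\]
More precisely, $E(t)\rightarrow0$ in $L^{2}$ and $f(t)-\bar{f}(t)\rightharpoonup0$ as $t\rightarrow\infty$ in $\mathcal{T}$.
\end{theorem}

\begin{remark}
Any datum satisfies the hypothesis of Theorem \ref{T2} after an arbitrarily small change. Theorem \ref{T3} applies to all uniformly bounded data that are close, in $L^{1}((1+|v|^{2})dx\,dv)$, to a given bounded nonincreasing function of $|v|$ of finite energy. This follows from Fatou's lemma, since rearrangement is a contraction in $L^{1}$.
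\end{remark}

\begin{remark}
We obtain no rate, and we do not remove the exceptional times. In Theorem \ref{T2} a slow drift of the field is not excluded. Every smooth domain is a $C^{1}$ limit of vessels of $\mathfrak{G}$, but nothing is asserted about the smooth domain itself.
\end{remark}

\subsection{Compactness.}

\begin{lemma}\label{comp}
Let $\Omega_{k}\rightharpoonup\Omega$ and let $f_{k}$ be $K$-bounded solutions in $\Omega_{k}$ on a compact time interval. A subsequence converges to a $K$-bounded solution $f$ in $\Omega$, in the following sense: $f_{k}(t)\rightharpoonup f(t)$ and $E_{k}(t)\rightarrow E(t)$ in $L^{2}$ uniformly in $t$, and $\rho_{k}\rightarrow\rho$ in $L_{t,x}^{3/2}$. If $\Omega_{k}\rightarrow\Omega$ in $\fD$ and the $f_{k}$ are specular, or isotropic, then so is $f$.
\end{lemma}

\begin{proof}
The equation gives equicontinuity in time against interior test functions. Hence, for a subsequence, $f_{k}(t_{k})\rightharpoonup f(t)$ and $\rho_{k}(t_{k})\rightharpoonup\rho(t)$ in $L^{5/3}$ whenever $t_{k}\rightarrow t$. The potentials have extensions bounded in $H^{1}$. These converge weakly, and strongly in $L^{5/2}$, to a function that solves (\ref{Poi}) in $\Omega$. Taking $\psi=\phi_{k}$ in (\ref{Poi}) shows that $\|E_{k}(t_{k})\|_{2}\rightarrow\|E(t)\|_{2}$.

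Since $f_{k}$ and $E_{k}f_{k}$ are locally bounded in $L^{2}$, the velocity averages of $f_{k}$ are locally compact \cite{DL1}. With the energy bound, this gives the strong convergence of $\rho_{k}$. If $\Omega_{k}\rightarrow\Omega$, normals and area elements converge uniformly after pulling back by $\Xi_{k}$. A weak-$\ast$ limit of the traces then satisfies (\ref{Green}) and inherits their symmetry.
\end{proof}

\section{Linear problem.}

In Sections 3 to 5 the bound $K$ is fixed, the time interval is $[0,T]$, and all vessels are smooth. We denote by $\fF(\Omega)$ the set of fields of all $K$-bounded solutions. It is compact in $L_{t,x}^{2}$ and bounded in $L^{\infty}W^{1,5/3}\subset L^{\infty}L^{15/4}$.

\subsection{Flights.}

Let $E$ be any gradient field in $L^{\infty}(0,T;W^{1,5/3}(\Omega))$ and let $\tilde{E}$ be a compactly supported Sobolev extension. The system $\dot{X}=V$, $\dot{V}=\tilde{E}(t,X)$ has a measure preserving flow, along which bounded solutions of the transport equation are constant \cite{DL2}. As in \cite{CDL} we use
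\begin{equation}
|\tilde{E}(t,x)-\tilde{E}(t,y)|\leq|x-y|\,(g(t,x)+g(t,y)),\label{max}
\end{equation}
where $g\in L^{\infty}L^{5/3}$ is a multiple of the maximal function of $\nabla\tilde{E}$. The function $g$ is integrable along almost every trajectory, and we discard the others.

A \emph{flight} is a maximal piece of a trajectory in $\cO=(0,T)\times\Omega\times\R^{3}$. Let $\Sigma^{\pm}$ be the parts of the lateral boundary where $\pm v\cdot n>0$, and put $\partial^{-}\cO=\Sigma^{-}\cup\{t=0\}$, $\partial^{+}\cO=\Sigma^{+}\cup\{t=T\}$. The flux measure $\m$ is $|v\cdot n|\,dS\,dv\,dt$ on $\Sigma^{\pm}$ and $dx\,dv$ on the two faces. The \emph{cosine law} is the probability $\pi^{-1}|\theta\cdot n|\,d\theta$ on a hemisphere. The next lemma is essentially known (cf. \cite{Mi1,FR}).

\begin{lemma}\label{flights}
Exactly one flight $\gamma_{\zeta}$ starts from $\m$-almost every $\zeta\in\partial^{-}\cO$. The map $S$ that sends $\zeta$ to the end of $\gamma_{\zeta}$ is a measure preserving bijection onto $\partial^{+}\cO$, up to null sets, and
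\begin{equation}
\int_{\cO}h=\int_{\partial^{-}\cO}\int_{\gamma_{\zeta}}h\,dt\,d\m(\zeta),\qquad h\geq0.\label{San}
\end{equation}
A bounded function satisfying (\ref{Green}) is constant on almost every flight and equals $f_{\partial}$ at the ends lying on the wall. In particular $\min(f,\lambda)$ satisfies (\ref{Green}) with trace $\min(f_{\partial},\lambda)$.
\end{lemma}

\begin{proof}
Put on the set of flights the image of the Lebesgue measure of $\cO$, divided by the duration. If a flight has a tangential end, the time that it spends within distance $\varepsilon$ of the wall, divided by $\varepsilon$, tends to infinity. This layer has volume $O(\varepsilon)$ for bounded speeds, so such flights are negligible by Fatou's lemma. By (\ref{max}) and Gronwall's lemma, a flight is determined by either of its ends.

Let $u$ be a test function whose support meets $\partial\cO$ only in $\partial^{+}\cO$. Computing $\int L_{E}u$ by the divergence theorem and along flights, we see that the final points are distributed according to $\m$. Computing $\int fL_{E}u$ in the same two ways identifies $f_{\partial}$. Initial points are treated alike.
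\end{proof}

\begin{lemma}\label{stab}
Let $\Omega_{k}\rightharpoonup\Omega$, and let $E_{k}$, $E$ be fields as above with $E_{k}\rightarrow E$ in $L_{t,x}^{2}$. The flight of $E_{k}$ through $z\in\cO$ converges uniformly, together with its ends, to that of $E$, locally in measure with respect to $z$. The same holds, with respect to $\m$, for flights starting or ending at a given point of a part of the boundary common to all the domains.
\end{lemma}

\begin{proof}
As long as $X_{k}\in\Omega_{k}$, the distance between the two trajectories is at most
\[
\exp\Big(\int(1+g(X_{k})+g(X))\,dt\Big)\int|E_{k}-\tilde{E}|(X_{k})\,dt .
\]
Stop when a speed exceeds a large constant. By (\ref{San}) the first factor is bounded in measure and the second tends to zero in measure. The ends converge because $X$ crosses $\partial\Omega$ transversally.
\end{proof}

\subsection{Jacobi fields.}

A \emph{Jacobi field} along a flight is a solution of $\ddot{J}=\nabla E(t,X)J$. These fields form a six-dimensional space. Since $\nabla E$ is symmetric, the Wronskian $\dot{J}_{1}\cdot J_{2}-J_{1}\cdot\dot{J}_{2}$ is constant. We need a boundary version of the differentiability in measure of \cite{LBL}.

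\begin{lemma}\label{var}
Let $\zeta_{h}$ be the local flow of a smooth vector field $(\delta t,\delta x,\delta v)$ on $\Sigma^{-}$. On the set of $\zeta=(t,x,v)$ with $S\zeta=(t',x',v')\in\Sigma^{+}$, the quotient $(S\zeta_{h}-S\zeta)/h$ converges locally in measure. Its limit $(\delta t',\delta x',\delta v')$ is determined by $\delta x'\cdot n(x')=0$ and by the Jacobi field with
\begin{align*}
J(t)&=\delta x-v\,\delta t, & \dot{J}(t)&=\delta v-E(t,x)\,\delta t,\\
J(t')&=\delta x'-v'\delta t', & \dot{J}(t')&=\delta v'-E(t',x')\,\delta t'.
\end{align*}
Consequently, a smooth relation between ends of flights that holds on a measurable set can be differentiated almost everywhere on that set.
\end{lemma}

\begin{proof}
Write $E=E_{1}+E_{2}$ with $E_{1}$ smooth and $E_{2}$ small in $L^{3/2}W^{1,3/2}$. During a time $O(h)$ after its start or before its end, a flight lies within distance $O(h)$ of the wall. The integral of $|E_{2}|$ over such a layer is at most $Ch\|E_{2}\|_{W^{1,1}}$. By (\ref{San}) and the trace theorem, the change of velocity during this time equals the elapsed time multiplied by the trace of $E$, up to an error that is $o(h)$ in measure.

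On the time interval common to the two flights, (\ref{max}) shows that $J_{h}=(X_{h}-X)/h$ and $\dot{J}_{h}$ are bounded in measure. Taylor's formula for $E_{1}$ and (\ref{max}) for $E_{2}$ give $\int|\ddot{J}_{h}-\nabla E(X)J_{h}|\,dt\rightarrow0$ in measure. By transversality the final times differ by $O(h)$, and the formulas follow. The last assertion holds because $1_{Y}(\zeta_{h})\rightarrow1_{Y}(\zeta)$ locally in measure for every measurable set $Y$.
\end{proof}

\subsection{Reflection laws.}

A \emph{reflection law} is a Markov kernel from $\Sigma^{+}$ to $\Sigma^{-}$ that preserves $t$, $x$, $|v|$ and the measure $\m$. Specular reflection is an example. Joining flights by such a law, we obtain a random path from each $z=(s,x,v)\in\cO$. We define
\begin{equation}
B(\alpha,\beta)=\int_{\cO}\alpha(z)\,\mathbb{E}_{z}\Big[\int_{s}^{T}\beta(t,X(t),V(t))\,dt\Big]dz .\label{B}
\end{equation}

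\begin{lemma}\label{paths}
For any reflection law, $|B(\alpha,\beta)|\leq T\|\alpha\|_{2}\|\beta\|_{2}$. Let $z$ be distributed according to Lebesgue measure on $\cO\cap\{|v|\leq R_{0}\}$. Then the expected counting measure of the hits on $\Sigma^{+}$ is at most $T\m$. The paths whose speed ever exceeds $R$ have measure at most $CR^{-3/4}$, where $C$ depends only on $T$, $R_{0}$, $|\Omega|$ and $\|E\|_{L^{\infty}L^{15/4}}$. In particular almost every path reaches time $T$ after finitely many reflections.
\end{lemma}

\begin{proof}
Start at time $s$ with a density bounded by one. By induction on $N$, the paths with at most $N$ reflections have density at most one, in $\cO$ and on $\Sigma^{\pm}$. This gives the bound on the hits and, by Schur's test, the bound on $B$.

Stop the paths when the speed reaches $R$. Let $w\leq1$ be the density of those not yet stopped, and $y(t)$ the integral of $\langle V(t)\rangle^{3/4}$ over all of them, where $\langle v\rangle^{2}=1+|v|^{2}$. Since $\int\langle v\rangle^{-1/4}w\,dv\leq C(\int\langle v\rangle^{3/4}w\,dv)^{11/15}$, we have $\dot{y}\leq C\|E\|_{15/4}\,y^{11/15}$. Hence $y$ is bounded independently of $R$.
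\end{proof}

\section{Walls on which no field can focus.}

\subsection{Corrugations.}

A \emph{patch} is an open part $P$ of the wall with piecewise smooth boundary and a continuous orthonormal frame on its closure. Let $p(y)=\operatorname{dist}(y,\mathbb{Z}^{2})^{2}$ and fix a small $a>0$. For small $\ell$, fill $P$ up to area $o(1)$ with disjoint cells of size $\sqrt{\ell}$. In each cell use the coordinates $y$ given by the frame on the tangent plane at its centre, and push the wall outwards by $a\ell\,p(y/\ell)$. Cut off this displacement in a margin of width $\ell^{3/4}$, and round off the edges of $p$ in a neighbourhood that shrinks as $\ell\rightarrow0$.

The result is a smooth vessel $\Omega_{\ell}\supset\Omega$, the \emph{corrugation} of $\Omega$ on $P$. We have $\Omega_{\ell}\rightharpoonup\Omega$. The slope of the new wall over the old one is at most $2a$, so $\Omega_{\ell}$ is close to $\Omega$ in $\fD$ if $a$ is small. Since $\nabla p$ is uniformly distributed on a square, we have:
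\begin{itemize}
\item[(N)] Under the flux measure of $\Omega_{\ell}$ over $P$, the joint distribution of $(t,x,v)$ and of the normal $\nu_{\ell}$ at $x$ has a limit that is absolutely continuous with respect to $dt\,dS\,dv\,d\nu$.
\end{itemize}

\subsection{Pairs of flights.}

Fix $R>0$. Consider two flights leaving the wall at $(t,x)$ with velocities $r\theta$ and $r\tilde{\theta}$, where $r\leq R$. We give such pairs the measure $\m_{2}$, which is $\m$ for the first flight and the cosine law for $\tilde{\theta}$. For a closed set $Z\subset\R^{3}\times\R^{3}$ and $d\geq0$ let
\[
\Phi_{d}(\Omega,Z)=\sup_{E\in\fF(\Omega)}\m_{2}\big\{x',\tilde{x}'\in\partial\Omega,\ |x'-\tilde{x}'|\leq d,\ (x,x')\in Z\big\},
\]
where $x'$ and $\tilde{x}'$ are the final positions.

\begin{proposition}\label{focus}
For every $\varepsilon>0$, the smooth vessels such that $\Phi_{d}(\Omega,\R^{6})<\varepsilon$ for some $d>0$ are dense in $\fD$.
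\end{proposition}

\begin{proof}
\textbf{Step 1: Reduction.} If $\Omega_{k}\rightarrow\Omega$ are smooth, $d_{k}\rightarrow0$ and $Z_{k}$ decreases to $Z$, then
\begin{equation}
\limsup\Phi_{d_{k}}(\Omega_{k},Z_{k})\leq\Phi_{0}(\Omega,Z).\label{usc}
\end{equation}
Indeed, we may assume that almost optimal fields converge. By Lemma \ref{stab} and (\ref{San}) the distributions of $(\zeta,S_{k}\zeta)$ converge to that of $(\zeta,S\zeta)$; no mass is lost, because the total fluxes converge. Hence $S_{k}\rightarrow S$ in measure after identifying the walls, and (\ref{usc}) follows.

Thus the condition $\Phi_{0}(\Omega,Z)<\varepsilon$ is open among smooth vessels. It suffices to prove that it is dense, for every $\varepsilon$, in two cases: (a) $Z$ is the diagonal; (b) $Z=Z_{1}\times Z_{2}$ with $Z_{1},Z_{2}$ compact and disjoint. For by (\ref{usc}) the diagonal can then be replaced by a neighbourhood of it, the remaining pairs $(x,x')$ are covered by finitely many sets of type (b), and a last use of (\ref{usc}) gives $d>0$.

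\textbf{Step 2: Passage to the limit.} In case (a) corrugate patches that cover the wall up to a null set. In case (b) corrugate patches that cover a neighbourhood of $Z_{2}\cap\partial\Omega$ up to a null set and stay away from $Z_{1}$. Call a flight of $\Omega$ from wall to wall \emph{steep} if $|\theta\cdot n|>10a$ at both ends.

The other flights from wall to wall with $r\leq R$ have a flux that tends to zero with $a$. This is uniform in $E\in\fF(\Omega)$, by compactness and Lemma \ref{stab}. Moreover, the total flux of $\Omega_{\ell}$ with $r\leq R$ exceeds that of $\Omega$ by $O(a^{2})$. Fix $a$ small, and suppose that $\Phi_{0}(\Omega_{\ell},Z)\geq\varepsilon$ for a sequence $\ell\rightarrow0$. Then there are $E_{\ell}\in\fF(\Omega_{\ell})$, converging to some $E\in\fF(\Omega)$ as in Lemma \ref{comp}, for which the event defining $\Phi_{0}$ keeps a positive measure among flights with steep limits. We shall derive a contradiction.

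In case (a) we keep only the first flight, which satisfies $x'=x$, and label it by an interior point. In case (b) we label the pair by $(t,x,r,\theta,\tilde{\theta})$. Prescribe Cauchy data of a Jacobi field at the time $s_{0}$ of the label, so that
\[
J_{\ell}(s)=J(s_{0})+(s-s_{0})\dot{J}(s_{0})+\int_{s_{0}}^{s}(s-\sigma)\nabla E_{\ell}(\sigma,X_{\ell})J_{\ell}\,d\sigma .
\]
We claim that $J_{\ell}\rightarrow J$ in measure, uniformly up to the ends. Away from the corrugated part of the wall, $\nabla E_{\ell}\rightarrow\nabla E$ in $L_{t,x}^{3/2}$ by Lemma \ref{comp} and local elliptic estimates. By (\ref{San}) and approximation of $\nabla E$ by continuous functions, the coefficients converge there in $L^{1}(d\sigma)$, in measure. Let $d_{\ell}$ be the distance to $\partial\Omega_{\ell}$. Interior estimates on Whitney cubes give $\|d_{\ell}\nabla E_{\ell}\|_{5/3}\leq C$, whence
\[
\int_{d_{\ell}<\eta}d_{\ell}\,|\nabla E_{\ell}|\,dx\leq C\eta^{2/5}.
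\]
Near a steep end we have $|s-\sigma|\leq Cd_{\ell}(X_{\ell}(\sigma))$. So the part of the integral near a corrugated end is uniformly small in measure, and the claim follows.

Let $\nu_{\ell}$ be the normal of $\Omega_{\ell}$ at $x'$. Let $\mu\neq0$ be a weak limit of the distributions of the label and $\nu_{\ell}$, restricted to our event. By (N) and the injectivity of $S$, the measure $\mu$ is absolutely continuous. In case (b) we use here that $\nu_{\ell}$ does not depend on $\tilde{\theta}$. Thus for a set of labels of positive measure, the relations obtained below in the limit hold for a set of $\nu\in S^{2}$ of positive measure.

\textbf{Step 3: Case (a).} Differentiate $x'=x$ in $\Omega_{\ell}$ with $\delta t=0$. We find that $J_{\ell}(t')-J_{\ell}(t)$ is parallel to $v'$ whenever $J_{\ell}(t)\cdot\nu_{\ell}=0$. In the limit this holds for two nonparallel vectors $\nu$. By linearity, there is a set of flights of $\Omega$ of positive measure on which $x'=x$ and
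\begin{equation}
J(t')-J(t)\in\R v'\quad\text{for every Jacobi field }J.\label{par}
\end{equation}
Differentiate $x'=x$ on this set with $\delta t=1$, $\delta x=0$. Then $J(t)=-v$ and $J(t')\in\R v'$. By (\ref{par}), $v'=-cv$, and $c>0$ because $v\cdot n<0<v'\cdot n$.

Next take $\delta t=0$, $\delta x=0$ and $\delta v=w\perp v$, $w\neq0$, with Jacobi field $J_{1}$. The Wronskian and (\ref{par}) give, for every $J$,
\[
\dot{J}_{1}(t')\cdot J(t')-J_{1}(t')\cdot\dot{J}(t')=w\cdot J(t)=w\cdot J(t').
\]
Hence $J_{1}(t')=0$ and $\dot{J}_{1}(t')=w$, that is, $\delta t'=0$ and $\delta v'=w$. Differentiating $v\times v'=0$ we get $(1+c)\,v\times w=0$, which is false.

\textbf{Step 4: Case (b).} Differentiate $x'=\tilde{x}'$ in $\Omega_{\ell}$ with $\delta t=0$ and pass to the limit. For every variation of $(x,r,\theta,\tilde{\theta})$, the lines $J(t')+\R v'$ and $\tilde{J}(\tilde{t}')+\R\tilde{v}'$ have a common point $\xi\perp\nu$. These variations give a five-dimensional space of fields $J$, while those with $J(t')\in\R v'$ form a space of dimension four. So we can choose a variation for which $\xi\neq0$. If $v'$ and $\tilde{v}'$ were not parallel, $\xi$ would not depend on $\nu$, and $\nu$ would be confined to a great circle. Therefore, in $\Omega$, a set of pairs of positive measure satisfies $x'=\tilde{x}'$ and $v'\times\tilde{v}'=0$.

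Differentiate these two relations with respect to $\theta$ alone. We obtain a two-dimensional space of Jacobi fields with $J(t)=0$, $\delta x'=0$ and $\delta v'=\lambda v'$. Their Wronskians vanish at time $t$. By Lemma \ref{var}, at time $t'$ they are equal to $|v'|^{2}(\lambda_{2}\,\delta t_{1}'-\lambda_{1}\,\delta t_{2}')$. Hence some nonzero field of this space has $\delta t'=\lambda=0$. Then $J(t')=\dot{J}(t')=0$, which is impossible.
\end{proof}

\section{Approximation of a random wall by a specular one.}

\subsection{The random wall.}

Consider the free billiard in the periodic layer $\{(y,x_{3}):0<x_{3}<ap(y)\}$. A particle enters at a uniformly distributed point of $\mathbb{T}^{2}\times\{0\}$ with direction $\theta$. By Liouville's theorem and Poincar\'{e} recurrence, almost every particle leaves after finitely many reflections, none of them tangential or at an edge. The law $k(\theta,d\theta')$ of the exit direction maps the cosine law to the cosine law. We denote by $\cK$ its action on densities, and by $\varpi$ the joint law of $(\theta,\theta')$ when $\theta$ follows the cosine law.

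The solid $\{x_{3}\geq ap\}$ is a union of strictly convex paraboloids. As in every dispersing billiard, a parallel beam becomes strictly divergent at the first reflection and remains so. The exit direction is thus almost everywhere a local diffeomorphism of the entry point. Hence $k(\theta,\cdot)$ \emph{is absolutely continuous} for almost every $\theta$.

Let $20a\leq\eta<1/2$. If $\theta_{3}\geq\eta$ there is exactly one reflection, and $\nu\mapsto\theta-2(\theta\cdot\nu)\nu$ is a local diffeomorphism at $\nu=e_{3}$. So the density of $k(\theta,\cdot)$ is bounded below on a ball of fixed radius around $\theta^{\ast}$. Chaining these balls over the cap we find, for any two functions $g^{\pm}$, a constant $c$ such that
\begin{equation}
\int_{\theta_{3}\geq\eta}|g^{+}-c|^{2}+\int_{\theta_{3}'\leq-\eta}|g^{-}-c|^{2}\leq C(a,\eta)\int|g^{+}(\theta)-g^{-}(\theta')|^{2}d\varpi .\label{Poinc}
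\end{equation}

Given a partition of the wall into patches, the kernel $k$, read in their frames, is a reflection law. We call it the \emph{random wall} and denote its form (\ref{B}) by $B_{\ast}$.

\begin{lemma}\label{diss}
Let $U$ be smooth, with $U=0$ for $t=0$, for $t=T$ and for $|v|\geq R_{0}$. On the wall assume that $MU=0$, and that $U=0$ where $|\theta\cdot n|<\eta$. Then $B_{\ast}(L_{E}U,L_{E}U)\leq CT$, where $C$ depends only on $a$, $\eta$, $R_{0}$, $\sup|U|$ and the area of the wall.
\end{lemma}

\begin{proof}
Let $h=L_{E}U$ and $0<\lambda<1$. Solve $L_{E}w=h$ along flights, with $w(0)=0$ and $w^{-}=\lambda\cK w^{+}$ for the traces on $\Sigma^{\mp}$. The series for the traces converges in $L^{2}(\m)$, and $B_{\lambda}=\int wh$ tends to $B_{\ast}(h,h)$ as $\lambda\rightarrow1$. Let $D$ be the integral of $|w^{+}(\theta)-w^{-}(\theta')|^{2}$ with respect to $\m\otimes k$. Integrating $L_{E}w^{2}=2wh$ along flights, we get
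\[
D=\|w^{+}\|^{2}-(2\lambda-\lambda^{2})\|\cK w^{+}\|^{2}\leq\|w^{+}\|^{2}-\|w^{-}\|^{2}\leq2B_{\lambda}.
\]
On the other hand $wh=L_{E}(wU-U^{2}/2)$, so
\[
B_{\lambda}=\int(wU-U^{2}/2)\,(v\cdot n)\,dS\,dv\,dt .
\]
Since $MU=0$, we may subtract from $w$ any function of $(t,x,r)$. Then (\ref{Poinc}) gives $B_{\lambda}\leq C\sqrt{TD}+CT$, and the lemma follows.
\end{proof}

Every smooth vessel has a neighbourhood $\fN$ in which the sets $\fF(\Omega)$ are uniformly bounded in $L^{\infty}L^{15/4}$. Indeed, after pulling back, (\ref{Poi}) is a small perturbation of a fixed Neumann problem that is well posed in $W^{1,15/4}$, and $L^{5/3}\subset(W^{1,15/11})^{\ast}$.

\begin{lemma}\label{return}
Let $\fN$ be such a neighbourhood and $\varepsilon>0$. There are a smooth $\Omega\in\fN$ and numbers $R>R_{0}$, $d>0$ with the following property. For every partition and every $E\in\fF(\Omega)$, outside a set of measure $\varepsilon$, the paths of the random wall starting from $\cO\cap\{|v|\leq R_{0}\}$ have speed at most $R$ and have no two hits within distance $d$ of each other.
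\end{lemma}

\begin{proof}
By Lemma \ref{paths} we can choose $R$ and then $N$, uniformly in $\fN$, so that outside a set of measure $\varepsilon/2$ the speed is at most $R$ and there are at most $N$ hits. The kernel $k(\theta,\cdot)$ is at most $\Lambda$ times the cosine law, plus a measure of mass $e_{\Lambda}(\theta)\leq1$ that tends to zero almost everywhere as $\Lambda\rightarrow\infty$.

Let $q(t,x,r)$ be the supremum over $y$ of the probability, under the cosine law, that the flight ends on the wall within distance $d$ of $y$. Given the past of a path arriving at $(t,x,r\theta)\in\Sigma^{+}$, the probability that its next hit is within distance $d$ of one of at most $N$ earlier ones is bounded by $N\Lambda q+e_{\Lambda}$. Now $q^{2}$ is at most the probability that two independent flights end on the wall within distance $2d$ of each other. By Lemma \ref{paths} and the Cauchy-Schwarz inequality, the remaining bad paths have measure at most
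\[
C_{R,T}\Big(N\Lambda\,\Phi_{2d}(\Omega,\R^{6})^{1/2}+\int e_{\Lambda}\,d\theta\Big).
\]
Choose $\Lambda$, and then choose $\Omega$ and $d$ by Proposition \ref{focus}.
\end{proof}

\subsection{One scale for each patch.}

Let $P_{1},\dots,P_{Q}$ be a partition of the wall of a smooth vessel $\Omega_{0}$, up to a null set. Let $\Omega_{j}$ be the corrugation of $\Omega_{j-1}$ on $P_{j}$ with period $\ell_{j}$. In $\Omega_{j}$ consider the paths that reflect randomly on $P_{j+1},\dots,P_{Q}$ and specularly elsewhere, and that are killed when they hit one of these patches for the second time. Let $B_{j}^{E}$ be the corresponding form (\ref{B}). Thus $B_{Q}^{E}$ describes the true specular dynamics in $\Omega_{Q}$.

\begin{lemma}\label{patch}
Fix $\Omega_{j-1}$, a number $\varepsilon>0$, and a precompact set $\mathcal{C}$ of nonnegative functions in $L^{2}((0,T)\times\Omega_{0}\times\R^{3})$. If $\ell_{j}$ is small, then for each $E\in\fF(\Omega_{j})$ there is $E'\in\fF(\Omega_{j-1})$ with
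\[
\|E-E'\|_{L_{t,x}^{2}}\leq\varepsilon,\qquad B_{j}^{E}(\alpha,\beta)\geq B_{j-1}^{E'}(\alpha,\beta)-\varepsilon\quad\text{for all }\alpha,\beta\in\mathcal{C}.
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_{j}$. By Lemma \ref{comp} and the equicontinuity of the forms, it suffices to show that $\liminf B_{j}^{E_{\ell}}(\alpha,\beta)\geq B_{j-1}^{E'}(\alpha,\beta)$ when $E_{\ell}\rightarrow E'$ and $\alpha,\beta\geq0$ are fixed.

A path in $\Omega_{j}$ consists of flights in $\Omega_{j-1}$ and of excursions into the cavities over $P_{j}$. The excursions define a contraction $\cK_{\ell}$ of $L^{2}(\m)$ over $P_{j}$. We claim that $\cK_{\ell}\rightarrow\cK$ weakly. For bounded speeds, the change of velocity caused by the field during an excursion has $\m$-integral at most $C\int_{0}^{T}\int_{\Omega_{j}\setminus\Omega_{j-1}}|E_{\ell}|$, which tends to zero. Trajectories of the periodic layer that avoid edges and tangencies are stable under small perturbations. So, after dilation by $1/\ell$, the excursions converge in measure to these trajectories. The entry point modulo the period becomes uniformly distributed under $\m$, and the claim follows.

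Expand $B_{j-1}^{E'}(\alpha,\beta)$ according to the itinerary of the path. This is the finite list that records, for each hit, whether it lies on $P_{j},\dots,P_{Q}$ or on the specular part. Each term is a scalar product involving flight operators and reflection operators, and $P_{j}$ occurs in it at most once. The quantity $B_{j}^{E_{\ell}}(\alpha,\beta)$ is at least the same sum with the flights of $E_{\ell}$ in $\Omega_{j-1}$ and with $\cK_{\ell}$ on $P_{j}$. By Lemmas \ref{flights} and \ref{stab}, the flight operators and their adjoints converge strongly in $L^{2}$. Each term has at most one factor that converges only weakly, so each term converges. Fatou's lemma concludes the proof.
\end{proof}

\subsection{Almost isotropy of all solutions.}

Let $u\in C_{c}^{\infty}((0,1)\times\R^{3}\times(\R^{3}\setminus0))$ satisfy $Mu\equiv0$. We measure the anisotropy of $f$ at the wall by
\[
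I_{u}(f,t)=\int f\,L_{E}[u(\cdot-t)] .
\]

\begin{proposition}\label{dense}
Let $\mathfrak{U}(u,K,\varepsilon)$ be the set of vessels, smooth or not, for which there is $T>1/\varepsilon$ such that every $K$-bounded specular solution on $[0,T]$ satisfies $\int_{0}^{T-1}|I_{u}(f,t)|\,dt<\varepsilon T$. This set is open and dense in $\fD$.
\end{proposition}

\begin{proof}
For fixed $T$, the vessels admitting a solution that violates the inequality form a closed set by Lemma \ref{comp}. This proves openness. For density, fix a smooth vessel and a smooth unit field $\tilde{n}$ extending its normal to a neighbourhood of the wall.

Let $\vartheta$ be smooth, equal to $0$ on $[-2,2]$ and to $1$ outside $[-3,3]$. Near the wall put $u'=\vartheta(\theta\cdot\tilde{n}/\eta)(u-\theta\cdot b)$, where $b(t,x,r)=O(\eta)$ is chosen so that $Mu'=0$, and cut off $u'$ further away. By (\ref{Green}), $|I_{u}-I_{u'}|\leq CK\eta$ in all nearby vessels. Fix $\eta$ so that this is less than $\varepsilon/2$. Choose a neighbourhood $\fN$ as in Lemma \ref{return}, in which $|n-\tilde{n}|<\eta$, and choose $a\leq\eta/20$. Both can be as small as we wish. For measurable $\sigma$ with $|\sigma|\leq1$ let
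\[
U=\int_{0}^{T-1}\sigma(t)\,u'(\cdot-t)\,dt .
\]
These functions satisfy the assumptions of Lemma \ref{diss}, and their derivatives are bounded independently of $\sigma$ and $T$. We claim that for every $T$ there is a vessel $\Omega_{Q}$, obtained from a smooth $\Omega_{0}\in\fN$ with arbitrarily small periods, such that
\begin{equation}
B_{Q}^{E}(L_{E}U,L_{E}U)\leq CT\quad\text{for all }\sigma\text{ and all }E\in\fF(\Omega_{Q}),\label{key}
\end{equation}
with $C$ independent of $T$.

For $\Omega_{0}\in\fN$ and $E'\in\fF(\Omega_{0})$, the functions $h=1_{\Omega_{0}}L_{E'}U$ are bounded in $L^{15/4}$ and supported in $|v|\leq R_{0}$. So there is a height $H\geq1$, uniform in $\fN$, such that replacing $h$ by its truncation $h_{H}$ changes the value at $(h,h)$ of any form of norm at most $T$ by less than $T$. Choose $\Omega_{0},R,d$ by Lemma \ref{return} with $H^{-2}$ in place of $\varepsilon$, and take patches of diameter at most $d$. Let $\chi$ be the indicator of $\Omega_{0}\times\{|v|\leq R\}$. The functions $(h_{H})_{\pm}$ and $H\chi-(h_{H})_{\pm}$ form a precompact set $\mathcal{C}$. Choose $\ell_{1},\dots,\ell_{Q}$ successively by Lemma \ref{patch}. Then each $E\in\fF(\Omega_{Q})$ is as close as we like to some $E'\in\fF(\Omega_{0})$ with $B_{Q}^{E}\geq B_{0}^{E'}-1$ on $\mathcal{C}\times\mathcal{C}$.

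Let $\alpha,\beta\in\{(h_{H})_{\pm}\}$. The paths that are killed or exceed the speed $R$ have measure at most $H^{-2}$. Hence $0\leq B_{\ast}^{E'}(\alpha,\beta)-B_{0}^{E'}(\alpha,\beta)\leq T$, and
\[
B_{Q}^{E}(\alpha,H\chi)\leq H\int(T-s)\,\alpha\,dz\leq B_{0}^{E'}(\alpha,H\chi)+T .
\]
Subtracting the lower bound for the pair $(\alpha,H\chi-\beta)$ gives an upper bound for the pair $(\alpha,\beta)$. Therefore $|B_{Q}^{E}(\alpha,\beta)-B_{\ast}^{E'}(\alpha,\beta)|\leq T+1$. Since $1_{\Omega_{Q}}L_{E}U$ is arbitrarily close to $h$ in $L^{2}$, Lemma \ref{diss} yields (\ref{key}).

Now let $f$ be a $K$-bounded specular solution in $\Omega_{Q}$ and take $\sigma(t)=\operatorname{sign}I_{u'}(f,t)$. By Lemmas \ref{flights} and \ref{paths}, $f$ is transported by a measure preserving flow $Z_{t}$. Thus
\[
\int_{0}^{T-1}|I_{u'}|\,dt=\int f(0,z)\int_{0}^{T}(L_{E}U)(t,Z_{t}z)\,dt\,dz\leq K\big(2B_{Q}^{E}(L_{E}U,L_{E}U)\big)^{1/2}.
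\]
This is at most $CK\sqrt{T}$, which is less than $\varepsilon T/2$ if $T$ was chosen large.
\end{proof}

\section{Test functions for isotropic solutions.}

Here $\Omega$ is any vessel. Our aim is to solve the free transport equation with the boundary condition $Mu=0$. This condition does not involve the normal, which is only continuous. For fixed speed we use the variable $s=rt$ and the operator $T_{0}=\partial_{s}+\theta\cdot\nabla_{x}$.

\subsection{A uniqueness property.}

The following argument is the usual one for the light ray transform (cf. \cite{St}).

\begin{lemma}\label{ray}
Let $\alpha(s,x)$ and $\beta(s,x)$ be scalar and vector tempered distributions supported in $|x|\leq R$. Assume that $\alpha+\theta\cdot\beta$ annihilates every smooth solution of $T_{0}u=0$ that has compact support in $s$ for bounded $x$. Then $\alpha=\partial_{s}p$ and $\beta=\nabla_{x}p$ for a distribution $p(s,x)$ supported in $|x|\leq R$. In particular, if $g(s,x,\theta)$ is tempered, is supported in $|x|\leq R$, and $T_{0}g$ is affine in $\theta$, then $g$ does not depend on $\theta$.
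\end{lemma}

\begin{proof}
Take $u=e^{-i\xi\cdot(x-s\theta)}Y(\theta)\chi(\varepsilon(s-x\cdot\theta))$, where $\chi$ is a cutoff and $Y$ vanishes near $\pm\xi/|\xi|$. By nonstationary phase, $\int u\,d\theta$ and $Mu$ converge as Schwartz functions of $s$ when $\varepsilon\rightarrow0$. Let $Y$ be a function of $\xi\cdot\theta$ multiplied by $1$, or by the sine or cosine of the azimuth around $\xi$. We find that $(\hat{\alpha},\hat{\beta})(\omega,\xi)$ is proportional to $(\omega,\xi)$ for $|\omega|<|\xi|$.

So the Fourier transform of $d(\alpha\,ds+\beta\cdot dx)$ vanishes in that region. Tested against a compactly supported function of $\omega$, it is entire in $\xi$ and zero for large real $\xi$. Hence the form is closed and equals $dp$, with $p$ constant for $|x|>R$; we take this constant to be zero. In the last assertion, $g-p$ solves $T_{0}(g-p)=0$ and has bounded support in $x$, so it vanishes.
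\end{proof}

\subsection{A boundary corrector.}

\begin{lemma}\label{corr}
Let $1<b<\infty$. There is an operator $\cW=\sum_{j\geq0}\cW_{j}$ from vector functions on $\R\times\partial\Omega$ to functions on $\R\times\Omega\times S^{2}$ such that $M\cW q=q$ on the wall and $T_{0}\cW q$ depends only on $s$. Each $\cW_{j}$ commutes with translations in $s$, enlarges supports in $s$ by at most $C(j+1)$, and has norm at most $C2^{-j}$ in $L^{b}$ and in $W^{1,b}$. If $q$ is the restriction of a Schwartz function, then $\cW q$ is $C^{1}$ and rapidly decreasing in $s$. It is smooth, with rapidly decreasing derivatives, if $\Omega$ is smooth.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Take a partition of unity $\chi_{i}$ on the wall, subordinate to small pieces $\Gamma_{i}$. For each $i$ choose a cap of directions around the normal. We require that a line with such a direction through a point of $\Gamma_{i}$ is transversal there, and does not meet the wall again in a fixed neighbourhood of $\Gamma_{i}$. Choose a smooth vector function $a_{i}(\theta)$ supported in the cap with $\int\theta\otimes a_{i}\,d\theta=\mathrm{Id}$. Put $\mathcal{V}=\sum\mathcal{V}_{i}$, where
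\[
\mathcal{V}_{i}q(s,y+\tau\theta,\theta)=a_{i}(\theta)\cdot(\chi_{i}q)(s-\tau,y),\qquad y\in\Gamma_{i},\ \tau\in\R,
\]
and $\mathcal{V}_{i}q=0$ on lines that miss $\Gamma_{i}$. Since $(y,\tau)$ is a $C^{1}$ function of $(x,\theta)$, the operator $\mathcal{V}$ is bounded in $L^{b}$ and $W^{1,b}$. We have $T_{0}\mathcal{V}q=0$, and $M\mathcal{V}q=q+\cN q$ on the wall. Here $\cN$ is a finite sum of operators
\[
q\mapsto\int_{\Gamma_{i}}N(x,y)\,q(s\pm|x-y|,y)\,dS_{y},
\]
whose kernels are continuous, smooth in $x$, and zero near the diagonal.

\textbf{Step 2: High frequencies.} At frequency $\omega$ in $s$, the fourth power of the $L^{2}(\partial\Omega)$ norm of such an operator is at most
\[
\iint\Big|\int N(x,y)^{T}N(x,y')\,e^{\pm i\omega(|x-y'|-|x-y|)}dS_{x}\Big|^{2}dS_{y}\,dS_{y'} .
\]
Given $x$ and $y$, the tangential gradient of the phase vanishes for at most two points $y'$ with $N(x,y')\neq0$. So for almost all $(y,y')$ the phase has an absolutely continuous distribution where the amplitude is nonzero. By the Riemann-Lebesgue lemma the expression tends to zero as $|\omega|\rightarrow\infty$. Let $P$ be a narrow mollifier in $s$. Then $\cN(1-P)$ is small in $L^{2}$ and uniformly bounded in $L^{1}$ and $L^{\infty}$. By interpolation we can fix $P$ so that its norm in $L^{b}$ is at most $1/4$.

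\textbf{Step 3: Low frequencies.} Consider the smooth functions $u$, compactly supported in $s$ for bounded $x$, such that $T_{0}u$ depends only on $s$. Their moments $Mu$ are dense in $L^{1}(\R;L^{b}(\partial\Omega))$. Indeed, let $\beta\in L^{\infty}(\R;L^{b'}(\partial\Omega))$ annihilate them. By Lemma \ref{ray}, $\beta\,dS=\nabla p$ with $\partial_{s}p=0$. The wall is connected, so $\beta=cn$ with $c$ constant. Test with $u=H(s-x\cdot\theta)-H(s)$, where $H$ is a smooth step from $0$ to $1$. The divergence theorem gives $4\pi|\Omega|c=0$.

The kernel of $\cN P$ is a continuous function of $y$ with values in $L^{1}(\R;L^{b}(\partial\Omega))$. Using a partition of unity in $y$, we find finitely many $u_{l}$ as above and bounded vector functions $\psi_{l}$ such that
\[
\mathcal{V}'q=\sum_{l}u_{l}\ast_{s}\int_{\partial\Omega}\psi_{l}\cdot q\,dS
\]
satisfies $\|\cN P-M\mathcal{V}'\|\leq1/4$ in $L^{b}$. Hence $M(\mathcal{V}-\mathcal{V}')=1+\mathcal{Q}$ with $\|\mathcal{Q}\|\leq1/2$. We set $\cW_{j}=(\mathcal{V}-\mathcal{V}')(-\mathcal{Q})^{j}$. The operator $\mathcal{Q}$ commutes with $\partial_{s}$, and derivatives of $\mathcal{Q}q$ in $x$ are controlled by derivatives of $q$ in $s$. This gives the remaining assertions.
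\end{proof}

\subsection{The response formula.}

Let $\Psi(t,x,v)$ be defined for $x\in\R^{3}$, with bounded support in $x$ and with support in an annulus in $v$. Put
\[
u_{0}=\int_{0}^{\infty}\Psi(t-\tau,x-\tau v,v)\,d\tau,\qquad q=Mu_{0}|_{\partial\Omega},\qquad u_{1}=\cW q,
\]
where $\cW$ acts for each $r$ in the variable $s=rt$. Define $\cR\Psi=u_{0}-u_{1}-(\bar{u}_{0}-\bar{u}_{1})$. Then $M\cR\Psi=0$ on the wall, and the divergence theorem gives $(\partial_{t}+v\cdot\nabla_{x})\cR\Psi=\Psi-\bar{\Psi}$. Therefore, if $f$ satisfies (\ref{Green}) for all times with an isotropic trace, and $\Psi$ is smooth and rapidly decreasing in $t$,
\begin{equation}
\int(f-\bar{f})\,\Psi=-\int f\,E\cdot\nabla_{v}\cR\Psi .\label{resp}
\end{equation}
Both integrals are over $\R\times\Omega\times\R^{3}$. By approximation, (\ref{resp}) extends to the less regular $\Psi$ used below.

The chain rule gives $r\partial_{r}u_{1}=[s,\cW]\partial_{s}q+\cW(r\partial_{r}q)$, and $[s,\cW_{j}]$ has norm at most $C(j+1)2^{-j}$. So for every $r$ and every time interval $I$,
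\begin{equation}
\|r\nabla_{v}u_{1}\|_{L^{b}(I\times\Omega\times S^{2})}\leq C\big\|e^{-cr\operatorname{dist}(t,I)}\,\mathcal{D}q\big\|_{L^{b}(\R\times\partial\Omega)},\label{u1}
\end{equation}
where $\mathcal{D}q=|q|+|\nabla_{x}q|+r^{-1}|\partial_{t}q|+r|\partial_{r}q|$. Since $\partial_{t}u_{0}=\Psi-v\cdot\nabla_{x}u_{0}$, no time derivative of $\Psi$ enters $\mathcal{D}q$.

Lemma \ref{ray} also applies to $\partial_{t}+v\cdot\nabla_{x}$ and to distributions on $\{v\neq0\}$ that are tempered in $t$. One passes to the variables $(s,r)$ and tests in $r$.

\section{Rigidity of entire isotropic solutions.}

\subsection{Small fields vanish.}

In this subsection $b=7/2$, $b'=7/5$, and
\[
[E]=\sup_{t}\|E\|_{L^{b'}(t,t+1;L^{2}(\Omega))}.
\]
Let $\chi_{V}(r)=\chi(r/V)$, $V\in2^{\mathbb{Z}}$, be a dyadic partition of unity.

\begin{lemma}\label{lin}
Let $f$ be an entire isotropic $K$-bounded solution, let $Y(\theta)$ be smooth, and let $\psi(t,x)$ be supported in a time interval of length one. Then
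\[
\Big|\int(f-\bar{f})\chi_{V}Y\psi\Big|\leq[E]\,\min\Big\{C\min(V^{2/7},V^{-1/14})\|\psi\|_{L^{b}H^{1}},\ C_{V}\|\psi\|_{L^{b}H^{27/28}}\Big\}.
\]
\end{lemma}

\begin{proof}
Extend $\psi$ to $\R^{3}$ and apply (\ref{resp}) to $\Psi=\chi_{V}Y\psi$. We treat $u_{0}$ as in \cite{LP}. Only $\tau\leq C/V$ contributes. If $\rho_{V}=\int_{r\sim V}f\,dv$, H\"{o}lder's inequality in $v$ gives
\[
\int_{r\sim V}f\,\big(\tau|\nabla\psi|+V^{-1}|\psi|\big)(t-\tau,x-\tau v)\,dv\leq C\tau^{-1/2}\big(\rho_{V}^{1/2}+V^{-1}\rho_{V}^{5/6}\big)\|\psi(t-\tau)\|_{H^{1}}.
\]
The bracket on the right has $L^{2}(\Omega)$ norm at most $C\min(V^{3/2},V^{-1})$. So $u_{0}$ contributes at most $C\min(V,V^{-3/2})[E]\,\|\psi\|_{L^{b}H^{1}}$. For fixed $V$, the Fourier transform in $x$, with variable $\xi$, and Plancherel's theorem in $\xi\cdot v$ also give $\|\nabla_{v}u_{0}(t)\|_{L^{2}(\Omega\times\R^{3})}\leq C_{V}\|\psi\|_{L^{2}H^{1/2}}$.

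We turn to $G=r^{2}|\nabla_{v}(\cR\Psi-u_{0})|$. The terms of $r\mathcal{D}q$ are the trace of $\psi$, and integrals over bounded radii $\tau$ of smoothly weighted spherical means of $\psi$ and $\nabla\psi$, taken at time $t-\tau/r$. Such a mean has a multiplier bounded by $C(1+\tau|\xi|)^{-1}$. It therefore maps $H^{-1/28}$ to $H^{13/14}$ with the integrable norm $C\tau^{-27/28}$. Functions of $H^{13/14}(\R^{3})$ have traces in $L^{b}(\partial\Omega)$. The derivative of $\bar{u}_{0}$ reduces to integrals and traces of $\psi$ by the divergence theorem. By (\ref{u1}), for each $r$,
\[
\|G\|_{L^{b}(I\times\Omega\times S^{2})}\leq Ce^{-cr\operatorname{dist}(I,\operatorname{supp}\psi)}\|\psi\|_{L^{b}H^{27/28}} .
\]
Apply H\"{o}lder's inequality in $dr\,d\theta\,dx$ to $E$, $G$, $f$ with exponents $2$, $7/2$, $14/3$. We use $\int_{r\sim V}f\,dr\,d\theta\,dx\leq C\min(V,V^{-4})$, and sum over intervals $I$ of length $\max(1,1/V)$. This part is bounded by
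\[
C\,V^{1/2+2/7}\min(V,V^{-4})^{3/14}\max(1,V^{-5/7})\,[E]\,\|\psi\|_{L^{b}H^{27/28}} ,
\]
and the factor depending on $V$ equals $\min(V^{2/7},V^{-1/14})$.
\end{proof}

\begin{proposition}\label{gap}
Let $A=0$. For every vessel and every $K$ there is $\delta>0$ such that an entire isotropic $K$-bounded solution with $\sup_{t}\|E(t)\|_{2}^{2}\leq\delta$ has $E=0$ and is a function of $|v|$ alone.
\end{proposition}

\begin{proof}
If $E=0$, then $f=\bar{f}$ by (\ref{resp}), and $\partial_{t}\bar{f}=-\overline{E\cdot\nabla_{v}f}=0$. So it suffices to exclude a sequence $f_{k}$ with $0<\delta_{k}=[E_{k}]\rightarrow0$. After translations in time, $e_{k}=E_{k}/\delta_{k}$ has norm at least $1/2$ in $L^{b'}(0,1;L^{2})$. Let $g_{k}=1_{\Omega}(f_{k}-\bar{f}_{k})/\delta_{k}$.

By Lemma \ref{lin}, $\varrho_{k,V}=\int\chi_{V}g_{k}\,dv$ is bounded in $L_{loc}^{b'}(\R;(H^{27/28})^{\ast})$. If $\bar{\psi}=0$, the equation gives
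\[
\int\varrho_{k,V}\,\partial_{t}\psi=-\int g_{k}\,\chi_{V}\,v\cdot\nabla_{x}\psi-\int f_{k}\,\psi\,e_{k}\cdot\nabla_{v}\chi_{V}.
\]
By the same lemma, with $r\chi$ in place of $\chi$, the derivative $\partial_{t}\varrho_{k,V}$ is bounded in $L_{loc}^{b'}(\R;(H^{2})^{\ast})$. The Aubin-Lions lemma shows that $\varrho_{k,V}$ is precompact in $L_{loc}^{b'}(\R;(H^{1})^{\ast})$, and the sum over $V$ converges in this space uniformly in $k$. By (\ref{Poi}), a subsequence of $e_{k}$ converges in $L_{loc}^{b'}(\R;L^{2})$ to a field $e=\nabla\varphi\neq0$, with $\bar{\varphi}=0$.

By (\ref{resp}), $g_{k}$ is bounded in distributions on $\{v\neq0\}$, uniformly in time. We may assume that $g_{k}\rightarrow g$ and $f_{k}\rightharpoonup F$. Here $F=F(r)\geq0$, because $f_{k}-\bar{f}_{k}$ and $\partial_{t}\bar{f}_{k}$ tend to zero. Passing to the limit in (\ref{resp}),
\[
\langle g,\Psi\rangle=-\int Fe\cdot\nabla_{v}\cR\Psi=-\int F\,e\cdot\partial_{r}(r^{2}M\cR\Psi)\,dr\,dx\,dt .
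\]
In the variable $s=rt$, the operator $r\cR$ does not depend on $r$ and is bounded in $L^{b}$, with exponential decay. So for $\Psi$ with fixed compact support, the last integral is controlled by the $L^{b}$ norms of $\Psi$, $\partial_{t}\Psi$ and $\partial_{r}\Psi$. Thus $g$ has no part concentrated on the wall.

The wall terms in the equation for $g_{k}$ are linear in $\theta$, and $\overline{e\cdot\nabla_{v}F}=0$. Hence
\[
(\partial_{t}+v\cdot\nabla_{x})g=-\theta\cdot e\,F'(r)+\theta\cdot\beta(t,x,r),
\]
with $\beta$ supported on the wall. By Lemma \ref{ray}, $g$ does not depend on $\theta$, so $r\nabla_{x}g=-eF'$ in $\Omega$. Since $\bar{g}=0$, we get $g=-\varphi F'/r$ and
\[
\sum_{V}\int\chi_{V}\,g\,dv=4\pi\varphi\sum_{V}\int F\,(r\chi_{V})'\,dr=\lambda\varphi,\qquad\lambda=4\pi\int_{0}^{\infty}F\,dr\geq0 .
\]
The limit of (\ref{Poi}) now gives $\int|\nabla\varphi|^{2}=-\lambda\int\varphi^{2}$. So $e=0$, a contradiction.
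\end{proof}

\subsection{A power tail makes the field stationary.}

For fast particles any field is a small perturbation. We use them to detect $\partial_{t}E$.

\begin{proposition}\label{tail}
Let $\Omega$ be smooth and let $f$ be an entire isotropic $K$-bounded solution such that, for some $c>0$,
\begin{equation}
\int\min(f(t),\lambda)\,dx\,dv\geq c\sqrt{\lambda}\qquad\text{for }0<\lambda<1,\ t\in\R.\label{tl}
\end{equation}
Then $E$ does not depend on $t$.
\end{proposition}

\begin{proof}
The continuity equation and (\ref{Poi}) give $\partial_{t}\phi\in L^{\infty}W^{1,5/4}$. Let $t_{0}$ be a Lebesgue point of this function and put $\psi=\partial_{t}\phi(t_{0})$. We must show that $\nabla\psi=0$.

\textbf{Step 1: Choice of a speed.} By Lemma \ref{flights}, $g=\min(f/\lambda,1)$ satisfies (\ref{Green}) with an isotropic trace. Its mass $\mathcal{M}\geq c\lambda^{-1/2}$ is constant in time, and $\int|v|^{2}g\leq K/\lambda\leq C\mathcal{M}^{2}$. So half of the mass lies in $|v|\leq C\mathcal{M}^{1/2}$. Among the dyadic shells $V\leq|v|<2V$, choose one that carries the largest mass at time $t_{0}$, and call this mass $\sigma V^{3}$. For small $\lambda$,
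\[
c\,\mathcal{M}/\log\mathcal{M}\leq\sigma V^{3}\leq CV^{3},\qquad\sigma V^{5}\leq C\mathcal{M}^{2}.
\]
Hence $V\rightarrow\infty$ as $\lambda\rightarrow0$, with $\mathcal{M}\leq C\sigma V^{3}\log V$ and $1/\sigma\leq CV\log^{2}V$. Define
\[
w(t,x,v)=\sigma^{-1}g(t_{0}+t/V,x,Vv),\qquad\hat{\phi}(t)=\phi(t_{0}+t/V),\qquad\hat{E}=\nabla\hat{\phi}.
\]
Then $w$ satisfies (\ref{Green}) with the field $V^{-2}\hat{E}$, and $\|w(t)\|_{L^{p}}\leq V^{1-1/p+o(1)}$ uniformly in $t$. In particular
\begin{equation}
\partial_{t}\bar{w}=-V^{-2}\,\overline{\hat{E}\cdot\nabla_{v}w}=O(V^{-2+4/15+o(1)})\label{slow}
\end{equation}
against $C^{1}$ functions of $r$ with fixed compact support in $(0,\infty)$. So along a sequence $\lambda\rightarrow0$, $\bar{w}(t)$ converges to a measure $F$ on $(0,\infty)$ that does not depend on $t$. By the choice of $V$, the measure $r^{2}F$ is nonzero and has bounded mass on dyadic intervals. Therefore $F'\neq0$.

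\textbf{Step 2: The error term.} Take $b=5/3$. Let $\mathcal{S}$ be the class of smooth functions on $\R\times\bar{\Omega}\times\R^{3}$ that are supported in an annulus in $v$ and decrease rapidly in $t$ with all derivatives. After extension in $x$, the operator $\cR$ maps $\mathcal{S}$ to itself. We claim that
\begin{equation}
V\int(w-\bar{w})\,\hat{E}\cdot\Theta\rightarrow0\qquad\text{for }\Theta\in\mathcal{S}^{3}.\label{err}
\end{equation}
Take $\Psi=\hat{E}\cdot\Theta$, using a Sobolev extension of $\hat{E}$. Then
\[
\mathcal{D}q\leq C\langle t\rangle^{-10}\Big(|\hat{E}(t,x)|+\int\frac{(|\hat{E}|+|\nabla\hat{E}|)(t-|x-y|/r,y)}{|x-y|^{2}}\,dy\Big).
\]
The kernel $|x-y|^{-2}$ maps $L^{b}$ of a ball to $W^{1,b}$, and so to $L^{b}(\partial\Omega)$. By Minkowski's inequality in $t$ and (\ref{u1}), $\nabla_{v}u_{1}$ is bounded in $L_{t}^{1}L_{x,v}^{b}$. The same bound for $\nabla_{v}u_{0}$ is immediate. By (\ref{resp}), the expression in (\ref{err}) is at most
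\[
CV^{-1}\sup_{t}\|w\|_{15/2}\|\hat{E}\|_{15/4}\leq V^{-2/15+o(1)} .
\]

\textbf{Step 3: The term of order $V^{-3}$.} We subtract the static response and put
\[
G=1_{\Omega}\big(V^{3}(w-\bar{w})+V\hat{\phi}\,r^{-1}\partial_{r}\bar{w}\big).
\]
Let $\Psi\in\mathcal{S}$ and $u=\cR\Psi$. By (\ref{resp}) and (\ref{err}),
\[
V^{3}\int(w-\bar{w})\Psi=V\int r^{-1}\partial_{r}\bar{w}\,(v\cdot\nabla\hat{\phi})\,u+o(1).
\]
Integrate by parts in $x$, using $Mu=0$ on the wall, $v\cdot\nabla_{x}u=\Psi-\bar{\Psi}-\partial_{t}u$, and the fact that $\hat{\phi}$ has mean zero. We obtain
\[
\int G\,\Psi=V\int r^{-1}\partial_{r}\bar{w}\,\hat{\phi}\,\partial_{t}u+o(1).
\]
Now integrate by parts in $t$. We have (\ref{slow}), and $V\partial_{t}\hat{\phi}$ is bounded in $L^{\infty}L^{1}$ and tends to $\psi$ in $L_{loc}^{1}(\R;L^{1}(\Omega))$. So the right-hand side tends to $-\langle\psi F'/r,u\rangle$. Thus $G$ converges to a distribution $G_{\infty}$ that is tempered in $t$ and supported in $\bar{\Omega}$.

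Up to wall terms that are linear in $\theta$, the distribution $(\partial_{t}+v\cdot\nabla_{x})G$ is $1_{\Omega}$ times
\[
-V\hat{E}\cdot\nabla_{v}(w-\bar{w})+V\,\overline{\hat{E}\cdot\nabla_{v}(w-\bar{w})}+V\partial_{t}\big(\hat{\phi}\,r^{-1}\partial_{r}\bar{w}\big).
\]
By (\ref{err}) and (\ref{slow}) it follows that
\[
(\partial_{t}+v\cdot\nabla_{x})G_{\infty}=1_{\Omega}\,\psi F'/r+\theta\cdot\beta(t,x,r),
\]
with $\beta$ supported on the wall. By Lemma \ref{ray}, $G_{\infty}$ does not depend on $\theta$. So in $\Omega$ we have $\nabla_{x}G_{\infty}=0$ and $\partial_{t}G_{\infty}=\psi F'/r$. Since $F'\neq0$, this forces $\nabla\psi=0$.
\end{proof}

\subsection{Proof of the main results.}

Let $\mathfrak{V}(K,c,\varepsilon)$ be the set of vessels in which every entire isotropic $K$-bounded solution with (\ref{tl}) satisfies $\max_{|t|\leq1}\|E(t)-E(0)\|_{2}<\varepsilon$. By concavity, (\ref{tl}) passes to the limits of Lemma \ref{comp}, so this set is open. It is dense by Proposition \ref{tail}.

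Let $\mathcal{U}$ be the family of functions $\chi(t,x,r)Y(\theta)$, where $\chi$ runs over a countable dense subset of $C_{c}^{\infty}((0,1)\times\R^{3}\times(0,\infty))$ and $Y$ over a basis of the spherical harmonics of degree different from one. We define $\mathfrak{G}$ as the intersection of all the sets $\mathfrak{U}(u,K,\varepsilon)$ and $\mathfrak{V}(K,c,\varepsilon)$, with $u\in\mathcal{U}$ and with $K,c,\varepsilon$ positive and rational. It is a dense $G_{\delta}$ set by Proposition \ref{dense} and Baire's theorem.

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
By (\ref{adm}), $f$ is $K$-bounded on $[0,\infty)$ for some rational $K$. Let $u\in\mathcal{U}$, and cut $[0,\infty)$ into intervals of the length $T>1/\varepsilon$ given by $\mathfrak{U}(u,K,\varepsilon)$. Since $I_{u}$ is bounded, the upper limit of the time averages of $|I_{u}(f,t)|$ is at most $C\varepsilon$. Hence it is zero. By a diagonal argument there is a set $\mathcal{T}$ of density one along which $I_{u}(f,t+\tau)\rightarrow0$ for all $u\in\mathcal{U}$ and all rational $\tau$.

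Let $t_{k}\rightarrow\infty$ in $\mathcal{T}$. By Lemma \ref{comp}, a subsequence of $f(t_{k}+\cdot)$ converges to an entire specular solution $g$, and $I_{u}(g,\tau)=0$ for these $u$ and $\tau$. By (\ref{Green}), $g_{\partial}\,\theta\cdot n=\theta\cdot\beta(t,x,r)$ almost everywhere, for some vector function $\beta$. Since $g_{\partial}$ is bounded, $\beta$ is parallel to $n$. So $g$ is isotropic.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
The lower bound on $f_{0}$ gives (\ref{tl}) at $t=0$, with some rational $c>0$. By (\ref{adm}) and conservation of mass, (\ref{tl}) holds for all $t\geq0$, and hence for every limit in Theorem \ref{T1}. As $\Omega\in\mathfrak{V}(K,c,\varepsilon)$ for all $\varepsilon$, the field of such a limit does not depend on time. The fields converge locally uniformly in time, and the assertion follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
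Taking $\lambda=f_{0}^{\sharp}(R)$ in (\ref{adm}) gives $\int_{|v|<R}f(t)\leq\int_{|v|<R}f_{0}^{\sharp}$ for every $R$. The masses are equal, so $\int|v|^{2}f(t)\geq\int|v|^{2}f_{0}^{\sharp}$. The energy inequality then yields $\|E(t)\|_{2}^{2}\leq\mathcal{G}(f_{0})$ for all $t$. Let $\delta$ be as in Proposition \ref{gap}. Every limit in Theorem \ref{T1} has zero field and is a function of $|v|$ alone. Therefore $E(t)\rightarrow0$ and $f(t)-\bar{f}(t)\rightharpoonup0$ along $\mathcal{T}$. Since $\|E(t)\|_{2}$ is bounded and $\mathcal{T}$ has density one, the time average of $\|E\|_{2}^{2}$ tends to zero.
\end{proof}

\end{document}
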